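\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}

\title[Simple-length multiplicities on once-punctured tori]{A power saving for simple-length multiplicities on once-punctured tori}
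\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $B_X$ be the stable-norm ball of a complete finite-area hyperbolic once-punctured torus $X$. We prove that $L\partial B_X$ contains $O_{X,\epsilon}((\log L)^{4/3+\epsilon})$ lattice points, which lowers the exponent $2$ of Doan, Li and Nguyen. The same bound follows for the number of simple closed geodesics of length $L$, and at most $O_\epsilon((\log\log 3n)^{4/3+\epsilon})$ Markoff triples have largest entry $n$. The proof uses two-variable Pad\'e approximants to series formed from the corners of $B_X$. For tori with a non-integral trace or a second Fuchsian Galois conjugate, and hence for all but countably many tori, we obtain the optimal multiplicity bound $2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complete finite-area hyperbolic once-punctured torus, and identify its integral first homology with $\Z^2$. Each pair $\pm w$ of primitive vectors is represented by one simple closed geodesic. McShane and Rivin \cite{MR} showed that its length is $\|w\|$, where $\|\cdot\|=\|\cdot\|_X$ is a norm on $\R^2$ with strictly convex unit ball $B_X$. The number $m_X(L)$ of unoriented simple closed geodesics of length $L$ therefore satisfies
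\[
m_X(L)\le \tfrac12\,\#(L\partial B_X\cap\Z^2).
\]

\subsection*{Boundary counting and multiplicities}
Schmutz Schaller conjectured that $m_X(L)\le6$ for all $X$ and $L$; see \cite{Sch,MP}. On the modular torus this is the Frobenius uniqueness conjecture for Markoff numbers \cite{Aig}. McShane and Parlier \cite{MP} proved that the multiplicities equal one on a Baire-generic surface.

For an arbitrary $X$, Jarn\'ik's theorem on strictly convex curves \cite{Jar} gives $O(L^{2/3})$ lattice points. Doan, Li and Nguyen \cite{DLN} showed that the turning of $\partial B_X$ is exponentially concentrated at rational directions of small height, and deduced that
\begin{equation}\label{eq:old}
\#(L\partial B_X\cap\Z^2)=O_X\bigl((\log L)^2\bigr).
\end{equation}
Gaster, Mart\'inez-Granado and Simon \cite{GMS} record \eqref{eq:old} as the best bound available for the modular torus, where even boundedness of the multiplicities is open.

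The square in \eqref{eq:old} counts the Farey gaps of height about $\log L$, each of which holds boundedly many of the points. As noted in \cite{DLN}, improving it requires showing that most of these gaps are empty. We do this by using the arithmetic of the traces.

\section*{Result statements}

\begin{theorem}\label{thm:main}
For every complete finite-area hyperbolic once-punctured torus $X$ and every $\epsilon>0$ there is $C_{X,\epsilon}$ such that, for all $L\ge2$,
\[
\#(L\partial B_X\cap\Z^2)\le C_{X,\epsilon}(\log L)^{4/3+\epsilon}.
\]
The same bound holds for $m_X(L)$.
\end{theorem}

For $w\in\Z^2$ put $x_w=2\cosh(\|w\|/2)$, and let $\K$ be the field generated by these traces. Call $X$ \emph{integral} if every $x_w$ is an algebraic integer. Three traces determine $X$, so only countably many tori are integral.

\begin{theorem}\label{thm:two}
Suppose that either
\begin{enumerate}
\item[(i)] $X$ is not integral, or
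\item[(ii)] some embedding $\sigma\colon\K\to\R$ satisfies $|\sigma(x_w)|\ne x_w$ for some $w$.
\end{enumerate}
Then $\#(L\partial B_X\cap\Z^2)\le4$ and $m_X(L)\le2$ for every $L>0$.
\end{theorem}

The bound $2$ is attained in the uncountable family of tori with a reflection symmetry. Theorem~\ref{thm:two} proves Schmutz Schaller's conjecture outside a countable set. It also proves it when $\K$ is a totally real number field, unless every $x_w^2$ is a rational integer. The modular torus is among these exceptions, and we do not prove bounded multiplicity for it.

Here is the plan for integral $X$. Several points of equal norm in one Farey cone give a linear relation, with integer coefficients of size $L^{O(1)}$, between values of certain power series in two Fenchel--Nielsen variables. We approximate these series simultaneously by quotients of integer combinations of traces. The relation makes a determinant of approximants vanish at $X$. On the other hand, congruences modulo primes show that the determinant is a nonzero series. For most cones of height above $(\log L)^{2/3+\epsilon}$ its leading term dominates at $X$, which is a contradiction.

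The general scheme is that of Siegel's method for values of $G$-functions \cite{Sie,Bom}. Nonvanishing by a dominant term is familiar from Mahler's method \cite{Mah}, and the congruence is the one behind Dwork's lemma \cite{Dw}. We have no differential or functional equation to exploit, and the congruence takes its place.

\subsection*{Markoff-fiber estimates}
On the modular torus, distinct Markoff triples with largest entry $n$ give distinct simple closed geodesics of trace $3n$ \cite{Cohn,Aig}. These have length $2\log n+O(1)$, so Theorem~\ref{thm:main} has the following consequence.

\begin{corollary}
For every $\epsilon>0$, the number of positive integer solutions of $a^2+b^2+n^2=3abn$ with $a\le b\le n$ is at most $C_\epsilon(\log\log 3n)^{4/3+\epsilon}$.
\end{corollary}

The corresponding exponent in \cite[Corollary 1.5]{DLN} is $2$.

\section*{Organization of the paper}
Section~\ref{sec:prelim} sets up Markoff maps and their expansions. Section~\ref{sec:two} proves Theorem~\ref{thm:two}. Section~\ref{sec:zero} introduces the corner series and proves a zero estimate for them. Section~\ref{sec:pade} contains the approximation argument, and Section~\ref{sec:count} deduces Theorem~\ref{thm:main}. Section~\ref{sec:further} explains what limits the exponent.

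\section{Preliminaries}\label{sec:prelim}

\textbf{Convention.} We write $\Lambda=\log L$. A \emph{Farey pair} is a basis $u,v$ of $\Z^2$, and $u,v,u+v$ is then a \emph{Farey triple}. Let $\Sigma=\{(q,p):0\le p\le q\}$. A nonzero $w=(q,p)\in\Sigma$ has \emph{height} $q_w=q\asymp\|w\|$ and \emph{slope} $p/q$. A primitive $w\in\Sigma$ with $q_w\ge2$ is the sum of a unique Farey pair in $\Sigma$, its \emph{parents}.

We use Siegel's lemma in the following form \cite[Lemma 2.9.1]{BG}. A system of $a$ homogeneous linear equations in $b>a$ unknowns, with integer coefficients bounded by $A\ge1$, has a nonzero integer solution bounded by $(bA)^{a/(b-a)}$.

\subsection{Markoff maps}
A \emph{Markoff map} \cite{Bow} is an even field-valued function $\phi$ on primitive vectors such that, for every Farey pair,
\begin{equation}\label{eq:fricke}
\phi(u+v)+\phi(u-v)=\phi(u)\phi(v),\qquad
\phi(u+v)\phi(u-v)=\phi(u)^2+\phi(v)^2 .
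\end{equation}
We extend it to $\Z^2$ by setting $\phi(jw)=y^j+y^{-j}$ when $\phi(w)=y+y^{-1}$.

We recall some standard facts. The values on one Farey triple may be any solution of $x^2+y^2+z^2=xyz$, and all other values are integer polynomials in these three. The maps $w\mapsto x_w$ of marked hyperbolic tori are exactly those given by positive real solutions. Finally, if $U,V,UV\in\mathrm{SL}_2$ have traces $\phi(u),\phi(v),\phi(u+v)$, then $\phi(au+bv)$ is the trace of a word with $|a|$ letters $U^{\sgn a}$ and $|b|$ letters $V^{\sgn b}$.

Part (b) of the next lemma is a case of Bowditch's connectedness theorem \cite{Bow}.

\begin{lemma}\label{lem:markoff}
Let $\phi$ be a complex Markoff map.
\begin{enumerate}
\item[(a)] For every Farey pair, $|\phi(au+bv)|\le2(1+|\phi(u)|)^{|a|}(1+|\phi(v)|)^{|b|}$.
\item[(b)] Let $R_0=\max\{2,|\phi(1,0)|\}$. If $w\in\Sigma$ has parents $w',w''$, then
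\[
\min\{|\phi(w')|,|\phi(w'')|\}\le\max\{R_0,|\phi(w)|\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{eq:fricke}, $\phi(u\pm v)$ are the roots of a quadratic, and the usual root bound gives $1+|\phi(u\pm v)|\le(1+|\phi(u)|)(1+|\phi(v)|)$. Induct over Farey sums. For multiples use $|y|^{\pm1}\le1+|y+y^{-1}|$.

(b) Call $w$ bad if $|\phi(w')|$ and $|\phi(w'')|$ both exceed $R_0$ and their maximum is at least $|\phi(w)|$. A counterexample is bad. For bad $w$, \eqref{eq:fricke} shows that $|\phi(w'-w'')|$ is at least that maximum. So the parent of larger height is also bad, unless $w=(2,1)$. But $(2,1)$ has the parent $(1,0)$ and is not bad.
\end{proof}

\subsection{Consequences of the normal-turn estimate}
The turn of a subset of $\partial B_X$ is the angular measure of its set of outward normals. We need two results of Doan, Li and Nguyen.

\begin{theorem}[{\cite[Theorem 1.1 and proof of Proposition 4.1]{DLN}}]\label{thm:dln}
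For $h\ge1$, the complement in $\partial B_X$ of the points $m/\|m\|$, with $m$ primitive and $\|m\|_\infty\le h$, has turn at most $C_Xe^{-c_Xh}$, where $c_X>0$. For each primitive $m$, the two extreme supporting functionals at $m/\|m\|$ differ by $\pm4\log\coth(\|m\|/2)\det(m,\cdot)$.
\end{theorem}

\begin{corollary}\label{cor:dln}
\begin{enumerate}
\item[(a)] There is $C_1=C_1(X)$ with the following property for large $L$. If $u,v\in\Sigma$ is a Farey pair with $q_u+q_v\ge C_1\Lambda$, then the closed cone spanned by $u,v$ contains at most four lattice points of $L\partial B_X$.
\item[(b)] For every $w\in\R^2$, with the sum over primitive $m$ up to sign,
\begin{equation}\label{eq:zonoid}
\|w\|=-\sum_{\pm m}|\det(m,w)|\log(1-4x_m^{-2}).
\end{equation}
\end{enumerate}
\end{corollary}

\begin{proof}
(a) Lattice vectors in the open cone have height at least $q_u+q_v$. For large $C_1$ the corresponding arc therefore has turn $o(L^{-2})$. Three lattice points on it would span a nondegenerate triangle of area $o(1)$, which is impossible. The two boundary rays add at most two points.

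(b) The corners of $B_X$ correspond to edges of the dual body $B_X^*$. By Theorem~\ref{thm:dln} these edges subtend the full angle at the origin. Radial projection is bi-Lipschitz on $\partial B_X^*$, so they have full arclength. The function $\lambda\mapsto\lambda(w)$ has total variation $4\|w\|$ on $\partial B_X^*$. Summing its variation over the edges, and using $\coth^2(\|m\|/2)=(1-4x_m^{-2})^{-1}$, gives \eqref{eq:zonoid}.
\end{proof}

The sum of \eqref{eq:zonoid} over a Farey triple is the logarithm of a product identity of Hines \cite{Hines}.

\subsection{Fenchel--Nielsen expansions}
Write $Z=(s,t)$ and $Z^{(a,b)}=s^at^b$. Put
\[
\kappa=\frac{1+s^2}{1-s^2},\qquad \kappa'=\frac{2s}{1-s^2},\qquad
U=\begin{pmatrix}s^{-1}&0\\0&s\end{pmatrix},\qquad
V=\begin{pmatrix}\kappa/t&\kappa'\\ \kappa'&\kappa t\end{pmatrix}.
\]
The traces of $U,V,UV$ solve $x^2+y^2+z^2=xyz$. They define a Markoff map $m\mapsto\theta_m(s,t)$ with
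\begin{equation}\label{eq:fan}
\theta_{(1,0)}=s+s^{-1},\qquad \theta_{(a,1)}=\kappa\,(s^{-a}t^{-1}+s^at).
\end{equation}

Let $\phi$ be a complex Markoff map and $u,v$ a Farey pair with $\phi(u)\ne0,\pm2$. Choose $s$ with $|s|\le1$ and $s+s^{-1}=\phi(u)$. By \eqref{eq:fricke}, $\phi(au+v)=As^{-a}+A's^a$ with $AA'=\kappa^2\neq0$. With $t=\kappa/A$ we get $\phi(au+bv)=\theta_{(a,b)}(s,t)$ for all $a,b$. We call $(s,t)$ the \emph{coordinates} of $\phi$ in the basis $u,v$. Teichm\"uller space is the region $0<s<1$, $t>0$.

The description by words shows that $\theta_{(a,b)}$ is an integer combination of the functions
\begin{equation}\label{eq:support}
s^it^j(1-s^2)^{-|b|},\qquad -|a|\le i\le|a|+2|b|,\quad |j|\le|b|.
\end{equation}
We expand it in $\Z[[s,t]][1/st]$. Given $\omega_1,\omega_2>0$, the monomial $Z^m$ has \emph{weight} $\omega(m)=\omega_1m_1+\omega_2m_2$. The least weight occurring in a series is its \emph{order}, and $\ord$ is a valuation.

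\begin{lemma}\label{lem:lead}
If $\omega(n)>0$, then $\ord(\theta_n-Z^{-n})>-\omega(n)$.
\end{lemma}

\begin{proof}
First let $\omega_1/\omega_2$ be irrational, so that leading terms are unique. The claim holds for $(1,0),(0,1),(1,1)$. Suppose it holds for a Farey pair $m,m'$, signed and ordered so that $\omega(m)>\omega(m')>0$. Then $\theta_{m+m'}\theta_{m-m'}=\theta_m^2+\theta_{m'}^2$ has leading term $Z^{-2m}$. So the claim holds for $m+m'$ if and only if it holds for $m-m'$. It therefore spreads to all primitive vectors, and then to their multiples.

For general $\omega$, let $Z^m\ne Z^{-n}$ occur in $\theta_n$. Then $\omega'(m+n)>0$ for a dense set of $\omega'$ near $\omega$, and so $\omega(m+n)>0$.
\end{proof}

Let $\Z^2_+=\{(a,b)\in\Z^2:a\ge0,\ b\ge1\}$. For $m\in\Z^2_+$, Lemma~\ref{lem:lead} and \eqref{eq:support} show that $Z^m\theta_m\in\Z[[s,t]]$ has constant term $1$. We evaluate our series in the complete Reinhardt domain
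\[
\cU=\{(s,t)\in\C^2:\ |s|<1,\ |t|<(1-|s|)/20\}.
\]

\begin{lemma}\label{lem:escape}
Let $m=(a,b)\in\Z^2_+$ be primitive, and let $(s,t)\in\cU$ with $st\ne0$. Then $|\theta_m|\ge10\cdot9^{b-1}|s|^{-a}$, and $Z^m\theta_m/\kappa^b$ is a product of $2b-1$ numbers within $1/10$ of $1$.
\end{lemma}

\begin{proof}
For $b=1$ use \eqref{eq:fan} and $|\kappa|\ge1-|s|$. For $b\ge2$, write $m$ as the sum of a Farey pair $m',m''\in\Z_+^2$. It suffices to prove inductively that
\[
|\theta_m/(\theta_{m'}\theta_{m''})-1|=|\theta_{m'-m''}/(\theta_{m'}\theta_{m''})|\le1/10 .
\]
If $m'-m''=\pm(1,0)$, the numerator on the right is at most $2/|s|$ and the denominator is at least $100/|s|$. Otherwise we may assume $m'-m''\in\Z^2_+$. The inductive hypothesis for $m'$ then gives $|\theta_{m'}|\ge9|\theta_{m'-m''}|$.
\end{proof}

For $w=(a,b)\in\Z^2_+$, let $E_w$ be the root of $E+E^{-1}=\theta_w$ with $|E|>1$. Thus $E_{jm}=E_m^j$, and $E_m=\theta_m\bigl(1+\sqrt{1-4\theta_m^{-2}}\bigr)/2$ for primitive $m$. By Lemma~\ref{lem:escape}, $Z^wE_w$ is holomorphic and nonvanishing on $\cU$, and
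\begin{equation}\label{eq:E}
\bigl|\log|Z^wE_w|\bigr|\le b\qquad\text{when }|s|\le1/2.
\end{equation}

\section{Non-integral traces and real conjugates}\label{sec:two}

The first case of Theorem~\ref{thm:two} follows from Vieta descent at a non-archimedean place. The same descent is used for polynomial Markoff triples by Concei\c c\~ao, Kelly and VanFossen and by Yan; see \cite{Yan}.

\begin{proof}[Proof of Theorem~\ref{thm:two}(i)]
The field $\K$ is finitely generated and some trace is not an algebraic integer. So $\K$ has a discrete non-archimedean absolute value for which some trace, and hence some member of each Farey triple, has $|x_w|>1$. Choose a Farey triple whose traces $|x|\le|y|\le|z|$ make $R=|z|>1$ minimal.

If $|y|<R$, replacing $z$ by $(x^2+y^2)/z$ lowers the maximum. Hence $|y|=R$, and $xyz=x^2+y^2+z^2$ gives $|x|\le1$. Write $x=x_e$. The traces $y_j$ of consecutive Farey neighbors of $e$ satisfy $y_{j-1}y_{j+1}=x^2+y_j^2$, so $|y_j|=R$ for all $j$.

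Now induct over Farey sums between consecutive neighbors. The first term dominates in $x_{m+m'}=x_mx_{m'}-x_{m-m'}$, so
\[
\max\{1,|x_w|\}=R^{|\det(e,w)|}
\]
for all primitive $w$. The formula extends to multiples, since $x_{jw}$ is a monic integer polynomial of degree $j$ in $x_w$. Thus $|\det(e,w)|$ is constant on $L\partial B_X\cap\Z^2$. This set lies on two lines, and strict convexity leaves at most four points.
\end{proof}

The infinitesimal part of the next lemma is due to Thurston \cite{Thu}. We include a direct verification.

\begin{lemma}\label{lem:three}
If $w_1,w_2,w_3\in\Z^2$ are pairwise nonparallel, then $X\mapsto[\|w_1\|_X:\|w_2\|_X:\|w_3\|_X]$ is injective on Teichm\"uller space.
\end{lemma}

\begin{proof}
Rescale the $w_i$ by nonzero real numbers so that their sum is zero. By strict convexity, the map takes values in the open triangle defined by the three strict triangle inequalities. By Thurston's compactification \cite{FLP}, every divergent sequence of tori has a subsequence whose rescaled lengths tend to $|\det(\mu,\cdot)|$ for some $\mu\ne0$. For this limit one triangle inequality is an equality. The map is therefore proper, and it suffices to show that it is a local diffeomorphism.

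If it is singular at some point, the three covectors $d\log\|w_i\|$ are collinear there. One of them, say the first, is then a convex combination of the other two. Take coordinates $(s,t)$ with $u$ parallel to $w_1$, and follow the path $(s^\tau,t^\tau)$ from $\tau=1$. Along it $d\log\|w_1\|=1$ at $\tau=1$.

With $y=\log(1/s)$ we have $\kappa=\coth y$ and $\kappa'=1/\sinh y$. Since $\coth$ is decreasing and $y\coth y>\log\sinh y$, there is $c>0$ such that
\[
V(\tau)_{ij}\le e^{-c(\tau-1)}V(1)_{ij}^{\,\tau}
\]
for $\tau$ slightly larger than $1$. The entries of $U^{\pm1}$ are simply raised to the power $\tau$. A class $w$ not parallel to $u$ is represented, up to sign, by a word in $U^{\pm1}$ and $V$ that contains $V$. Apply $\sum a_i^\tau\le(\sum a_i)^\tau$ to the entries of powers of this word. This gives $\|w\|_\tau\le\tau\|w\|_1-2c(\tau-1)$, where the subscript is the path parameter. So $d\log\|w_i\|<1$ along the path for $i=2,3$, a contradiction.
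\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}(ii)]
The image under $\sigma$ of a Farey triple of traces is a nonzero real solution of $x^2+y^2+z^2=xyz$. It is positive up to changing two signs, and this change only affects the signs of the Markoff map. Thus $|\sigma(x_w)|$ are the traces of a marked torus $X'\ne X$. Lattice points of equal $X$-norm have equal $X'$-norm. By Lemma~\ref{lem:three} they occupy at most two directions.
\end{proof}

\section{Corner series and a zero estimate}\label{sec:zero}

For primitive $m\in\Z^2_+$ and real $\beta\ge0$, define
\[
c_m=-\log(1-4\theta_m^{-2}),\qquad
F_\beta=\sum_{\substack{m=(a,b)\text{ primitive}\\ b\ge1,\ a/b>\beta}}c_m\,m\ \in\ \Q[[s,t]]^2 .
\]
The series $c_m$ is $4Z^{2m}$ times a power series with constant term $1$. Lemma~\ref{lem:escape} gives $|c_m|\le9^{-b}|s|^{2a}$ on $\cU$. So $F_\beta$ is holomorphic on $\cU$, and
\begin{equation}\label{eq:Fbound}
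|F_\beta|\le C(1-|s|)^{-2}
\end{equation}
with an absolute constant $C$.

\begin{lemma}\label{lem:relation}
Let $w_i=(a_i,b_i)\in\Z^2_+$ and $\beta_i=a_i/b_i$. If integers $N_i$ satisfy $\sum N_iw_i=0$, then on $\cU$
\[
\prod_iE_{w_i}^{N_i}=\exp\Phi_N,\qquad\text{where}\quad \Phi_N=\sum_iN_i\det(F_{\beta_i},w_i).
\]
\end{lemma}

\begin{proof}
Both sides are holomorphic on $\cU$, so we may assume $s,t>0$. Then $(s,t)$ defines a hyperbolic torus with $E_w=e^{\|w\|/2}$. Apply \eqref{eq:zonoid} and $|y|=2\max\{y,0\}-y$. The linear terms cancel because $\sum N_iw_i=0$, and so does the contribution of $m=(1,0)$. For $m=(a,b)$ with $b\ge1$, we have $\det(m,w_i)>0$ exactly when $a/b>\beta_i$.
\end{proof}

For a series $f=\sum_lf_l(s)t^l$, call $f_l$ its $l$th \emph{layer}. The layers of $F_\beta$ have three properties.

First, let $T(a,b)=(a+b,b)$. By \eqref{eq:fan}, $\theta_{Tm}(s,t)=\theta_m(s,st)$. Hence
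\begin{equation}\label{eq:twist}
F_{\beta+n,l}=s^{nl}\,T^nF_{\beta,l}\qquad(n=0,1,2,\dots).
\end{equation}

Second, the layers are rational functions of $s$. This is true for each $c_m$, and only vectors with $2b\le l$ contribute to layer $l$. So $(1-s^lT)F_{\beta,l}=F_{\beta,l}-F_{\beta+1,l}$ is a finite sum of rational vectors.

Third, each coordinate $f$ of $F_\beta$ is a formally convergent integer combination of series $\log G$ with $G\in1+t\Z[[s,t]]$. For a prime $p$ we have $G^p/G(s^p,t^p)\in1+pt\Z[[s,t]]$, and the logarithm of this quotient lies in $p\Z_{(p)}[[s,t]]$. Consequently
\begin{equation}\label{eq:frob}
lf_l\in\Z[[s]]\quad(l\ge1),\qquad\quad pf_{pl}(s)\equiv f_l(s^p)\pmod p\quad(1\le l<p),
\end{equation}
where the first assertion comes from differentiating in $t$.

Fix $k\ge1$ and $M\ge1$, and put $r=2k$. A \emph{configuration} is a sequence $0\le\beta_1<\dots<\beta_k$ with $\beta_{i+1}-\beta_i\ge1/M$. Its \emph{corner series} $f_1,\dots,f_r$ are the coordinates of $F_{\beta_1},\dots,F_{\beta_k}$. We write $f_{j,l}$ for the layers of $f_j$.

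\begin{lemma}\label{lem:minor}
There is an integer $B_0=B_0(k,M)$ such that every configuration has $r$ layers $l_1,\dots,l_r\le B_0$ for which $\delta(s)=\det(f_{j,l_i}(s))$ is nonzero. Moreover, its lowest term has degree at most $B_0(1+\beta_k)$, and the coefficient of that term has numerator and denominator at most $B_0$ in absolute value.
\end{lemma}

\begin{proof}
Otherwise take a sequence of configurations that fail for $B_0=1,2,\dots$. Pass to a subsequence on which each $\lfloor\beta_{i+1}\rfloor-\lfloor\beta_i\rfloor$ is constant or tends to infinity, and each fractional part is constant or strictly monotone. Cut $\{1,\dots,k\}$ at the unbounded differences into consecutive blocks $I_1,\dots,I_g$. Let $n_\nu$ be the integer part of the first $\beta_i$ in block $I_\nu$.

For $i\in I_\nu$, the numbers $\beta_i-n_\nu$ tend to a limit $\gamma_i$, and these limits are distinct within a block. Each layer of $F_{\beta_i-n_\nu}$ is eventually equal to the same layer of a fixed series $F_i^*$. This series is $F_{\gamma_i}$, possibly with the term $a/b=\gamma_i$ added. It also has rational layers and satisfies \eqref{eq:frob}.

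\textbf{Step 1: one block.} Let $f_j^*$ be the $2|I_\nu|$ coordinates of the $F_i^*$ with $i\in I_\nu$. We claim that, for every $l_0$, they have a nonzero maximal minor using only layers above $l_0$.

If not, rationality gives polynomials $A_j\in\Z[s]$, not all vanishing at $0$, with $\sum_jA_jf^*_{j,l}=0$ for all $l>l_0$. Fix $l\ge1$ and a prime $p$ exceeding $l$, $l_0$ and the degrees of the $A_j$. Apply \eqref{eq:frob} to layer $pl$ and keep the exponents divisible by $p$. This gives $\sum_jA_j(0)f^*_{j,l}\equiv0\pmod p$. As $p$ is arbitrarily large, $\sum_jA_j(0)f_j^*=0$.

This last sum has the form $\sum_m\mu(m)c_m$. Here $\mu(m)=\sum_i\mu_i(m)$, taken over those $i$ for which $m$ occurs in $F^*_i$, and the $\mu_i$ are linear forms, not all zero. The $c_m$ have distinct lowest terms $4Z^{2m}$, so every $\mu(m)$ vanishes. But if $\mu_i$ is the first nonzero form, then $\mu(m)=\mu_i(m)$ whenever $a/b$ is slightly larger than $\gamma_i$. This contradiction proves the claim.

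\textbf{Step 2: all blocks.} Use Step 1 to choose sets of layers $\cL_g<\cL_{g-1}<\dots<\cL_1$ such that $\cL_\nu$ gives a nonzero minor for block $I_\nu$. Let $\delta$ be the determinant on their union. By \eqref{eq:twist}, $\det T=1$ and Laplace expansion, we eventually have
\[
\delta=\sum_{(\cL'_\nu)}\pm\,s^{\sum_\nu n_\nu S(\cL'_\nu)}\prod_\nu\delta_\nu(\cL'_\nu).
\]
The sum is over partitions of the union with $|\cL'_\nu|=|\cL_\nu|$, the number $S(\cL')$ is the sum of the elements of $\cL'$, and the $\delta_\nu$ are minors of the fixed series $F_i^*$.

The chosen partition gives the smallest layers to the largest $n_\nu$. By summation by parts, every other partition has an exponent of $s$ larger by at least $\min_\nu(n_{\nu+1}-n_\nu)$, which tends to infinity. So the lowest term of $\delta$ eventually has a fixed nonzero coefficient and degree $O(1+\beta_k)$. This contradicts the choice of the sequence.
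\end{proof}

\begin{proposition}[Zero estimate]\label{prop:zero}
There is $B=B(k,M)$ with the following property for every configuration. Let $A_1,\dots,A_r\in\Z[s,t]$, not all zero, have degree at most $I$ in $s$ and at most $J\ge1$ in $t$. Then $\sum_jA_jf_j$ contains a monomial $s^at^b$ with
\[
a\le I+B(1+\beta_k)J,\qquad b\le BJ .
\]
\end{proposition}

\begin{proof}
We may assume that the coefficients of the $A_j$ have no common factor. Choose a prime $p$ with $\max\{J,B_0\}<p\le2B_0J$. Choose $b_0\le J$ such that the layers $A_{j,b_0}$ do not all vanish modulo $p$.

Let $l_i$ and $\delta$ be as in Lemma~\ref{lem:minor}. Since $J<p$, \eqref{eq:frob} shows that layer $pl_i+b_0$ of $p\sum_jA_jf_j$ is congruent modulo $p$ to
\[
G_i(s)=\sum_jA_{j,b_0}(s)\,f_{j,l_i}(s^p).
\]
By Cramer's rule, each $\delta(s^p)A_{j,b_0}(s)$ lies in the ideal of $\mathbb F_p[[s]]$ generated by the $G_i$. The lowest coefficient of $\delta$ is a unit modulo $p$. Hence some $G_i$ has a nonzero term of degree at most $I+pB_0(1+\beta_k)$. We may take $B=2B_0^2+1$.
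\end{proof}

\section{Pad\'e approximation in a Farey cone}\label{sec:pade}

From now on $X$ is integral. Put $d=[\K:\Q]$, $k=d+4$ and $r=2k$.

\begin{definition}
Let $Y\ge1$. A primitive vector $u\in\Sigma$ is \emph{$Y$-resonant} if some nonzero $e=(e_1,e_2)\in\Z^2$ satisfies $|e_1|\le Y$ and $|\det(u,e)|\le Y$.
\end{definition}

\begin{proposition}\label{prop:local}
Fix $M\ge1$, and let $L$ be sufficiently large in terms of $X$ and $M$. Let $u,v\in\Sigma$ be a Farey pair with $q_u<q_v$. Suppose that $L\partial B_X$ contains $k$ points $a_iu+b_iv$, with $w_i=(a_i,b_i)\in\Z^2_+$, whose ratios $\beta_i=a_i/b_i$ satisfy
\begin{equation}\label{eq:config}
0\le\beta_1<1,\qquad \beta_{i+1}-\beta_i\ge1/M,\qquad \beta_k\le Mq_v/q_u .
\end{equation}
Then $u$ is $Y$-resonant for $Y=(1+\Lambda/q_v)(\log\Lambda)^2$.
\end{proposition}

\begin{proof}
Suppose that $u$ is not $Y$-resonant. All constants below depend only on $X$ and $M$, and $o(\cdot)$ refers to $L\to\infty$. Taking $e=u$ shows that $q_u>Y$. Since $k\ge5$, Corollary~\ref{cor:dln}(a) gives $q_v=O(\Lambda)$. With $H=(1+\Lambda/q_v)\log\Lambda$, we therefore have
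\begin{equation}\label{eq:sizes}
Y=O(\Lambda),\qquad H=o(Y),\qquad (\Lambda/q_u)\log\Lambda=o(\Lambda).
\end{equation}

\textbf{Step 1: the weights.}
Let $Z_0=(e^{-\omega_1},e^{-\omega_2})$ be the coordinates of $X$ in the basis $u,v$, so that $\omega_1=\|u\|/2$. By \eqref{eq:fan}, $\|nu+v\|-n\|u\|\to2\omega_2+2\log\kappa$ as $n\to\infty$. Also $v=(q_v/q_u)u\pm(0,1/q_u)$ and $\log\kappa=O(1/q_u)$. Hence
\[
\omega_2=(q_v/q_u)\,\omega_1+O(1/q_u).
\]
In particular $\omega_1\asymp q_u$, $\omega_2\asymp q_v$ and $\omega_1<\omega_2$. All orders will be taken with respect to these weights.

Let $0\ne n\in\Z^2$ with $|n_2|\le Y$, and put $e=n_1u+n_2v$. Non-resonance gives $|e_1|>Y$, while $\omega(n)=(\omega_1/q_u)e_1+O(1)$. So there is $c>0$ with
\begin{equation}\label{eq:sep}
|\omega(n)|\ge cY\qquad(n\ne0,\ |n_2|\le Y).
\end{equation}

\textbf{Step 2: the conjugates.}
Each embedding $\sigma\colon\K\to\C$ gives a Markoff map $\phi(w)=\sigma(x_w)$. Call $\sigma$ \emph{small} if $|\phi(u)|\le\Lambda^{10}$, and \emph{large} otherwise. The identity embedding is large. The parents of $v$ are $u$ and $v-u$. The parents of $u$ are $u'=v-j_0u$ and $u-u'$, for some $1\le j_0\le q_v/q_u$.

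Let $\sigma$ be small. By Lemma~\ref{lem:markoff}(b) one parent of $u$ has $|\phi|\le\Lambda^{10}$, and by part (a) both have $|\phi|\le\Lambda^{21}$. Write $n_1u+n_2v=(n_1+j_0n_2)u+n_2u'$. Part (a) and \eqref{eq:sizes} give
\begin{equation}\label{eq:small}
|\sigma(x_{n_1u+n_2v})|\le L^{o(1)}\qquad\text{whenever }|n_1|\omega_1,\ |n_2|\omega_2=O(\Lambda).
\end{equation}

Let $\sigma$ be large. Put $R=|\phi(u)|$, and let $Z_\sigma=(s,t)$ be the coordinates of $\phi$. Then $|s|\sim1/R$ and $\kappa\sim1$. We claim that $|t|<3R^{-1/2}$. If not, \eqref{eq:fan} gives $|\phi(v-ju)|\ge(1-o(1))R|t|$ for all $j\ge1$. Lemma~\ref{lem:markoff}(b) applied to $u$ then gives $|t|\le2$. It follows that $|\phi(v)|\le R^{1/2}/2$ and $|\phi(v-u)|\ge2R^{1/2}$, contradicting the same lemma applied to $v$. Thus
\begin{equation}\label{eq:tiny}
|s|,\ |t|\le3\Lambda^{-5},
\end{equation}
and $Z_\sigma\in\cU$.

The numbers $\theta_{w_i}(Z_\sigma)$ all equal $\sigma(2\cosh(L/2))$, so $E_{w_i}(Z_\sigma)$ does not depend on $i$. Write its modulus as $e^{\gamma_\sigma L/2}$. Then $\gamma_\sigma>0$, and $\gamma_\sigma=O(1)$ by Lemma~\ref{lem:markoff}(a) in the standard basis. For the identity embedding $\gamma_\sigma=1$.

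Let $\omega^\sigma=(-\log|s|,-\log|t|)$ and $\psi=\omega^\sigma-\gamma_\sigma\omega$. Applying \eqref{eq:E} at $Z_\sigma$ and at $Z_0$ gives $\psi_1\beta_i+\psi_2=O(1)$. Taking $i=1,2$ and using \eqref{eq:config}, we obtain
\begin{equation}\label{eq:prop}
\omega^\sigma=\gamma_\sigma\omega+O(1).
\end{equation}

\textbf{Step 3: a linear relation.}
By strict convexity, the vectors $(a_i,b_i,1)$ span $\R^3$. So the equations $\sum N_iw_i=0$ and $\sum N_i=0$ have $k-3=d+1$ independent integer solutions of size $O(L^2)$. For each of them and each large $\sigma$, Lemma~\ref{lem:relation} gives $\Phi_N(Z_\sigma)\in2\pi i\Z$. By \eqref{eq:Fbound} this number is $O(L^3)$.

There are at most $d$ large embeddings. By Siegel's lemma, some nontrivial integer combination $N$ of these solutions has size $O(L^{3d+2})$ and satisfies $\Phi_N(Z_\sigma)=0$ for all of them. Let $f_1,\dots,f_r$ be the corner series of $\beta_1,\dots,\beta_k$. The coefficients of $\Phi_N$ in these series are $N_ib_i$ and $-N_ia_i$. We have found $0\ne\nu\in\Z^r$ with
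\begin{equation}\label{eq:nu}
|\nu_j|\le L^{3d+4},\qquad \sum_j\nu_jf_j(Z_\sigma)=0\quad\text{for all large }\sigma .
\end{equation}

\textbf{Step 4: the approximants.}
Let $|\cdot|_*$ be the supremum norm on the torus $|s|=\rho_1=1-1/\Lambda$, $|t|=\rho_2=\Lambda^{-2}$, which lies in $\cU$. For $D>0$ put
\[
\cC_D=\{m\in\Z^2:m_1\omega_1\ge-D,\ m_2\omega_2\ge-D\}.
\]
Let $\cA_D$ be the $\Z$-span of the functions $s^it^j(1-s^2)^{-l}$ with $-D\le i\omega_1\le3D$, $|j|\omega_2\le D$ and $0\le l\omega_2\le D$. Then $\cA_D\cA_{D'}\subset\cA_{D+D'}$, and elements of $\cA_D$ have exponents in $\cC_D$.

Suppose that $|n_i|\omega_i\le D=O(\Lambda)$ for $i=1,2$. Then $\theta_n\in\cA_D$ by \eqref{eq:support}. On the torus, $U^{\pm1}$ has operator norm $1/\rho_1$ and $V^{\pm1}$ has norm $O(\Lambda^3)$. Together with \eqref{eq:Fbound}, this gives
\begin{equation}\label{eq:heights}
|\theta_n|_*\le e^{O(H)},\qquad \rho^{-n}\le e^{O(H)},\qquad |f_j|_*\le e^{O(H)} .
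\end{equation}

Fix $W=O(\Lambda)$ with $W\ge\omega_2$ and $W\ge d(3d+5)\Lambda$. We claim that, for $256rW\le D=O(\Lambda)$, there are $Q,P_1,\dots,P_r$ with the following properties. They are integer combinations of the $\theta_n$ with $|n_i|\omega_i\le D$, their coefficients are at most $e^{O(H)}$, and
\begin{equation}\label{eq:pade}
\ord Q\le-D,\qquad \ord\cE_j>W,\quad\text{where }\cE_j=Qf_j-P_j .
\end{equation}

Put $\Omega=D^2/(\omega_1\omega_2)=O(\Lambda^2)$. For $Q$ use the $\theta_n$ with $D/2\le n_i\omega_i\le D$ for $i=1,2$. There are at least $\Omega/16$ of these. For each $P_j$ use the $\theta_n$ with $|n_i|\omega_i\le D$ and $\omega(n)>0$. Their number $\Omega'$ is at most $5\Omega$.

For each $j$ we impose one equation for each $m\in\cC_D$ with $\omega(m)\le W$. The map $n\mapsto-n$ shows that exactly $\Omega'$ of these $m$ have $\omega(m)<0$. The number with $0\le\omega(m)\le W$ is at most
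\[
\frac{4D}{\omega_2}\cdot\frac{2W}{\omega_1}\le\frac{\Omega}{32r}.
\]
So there are at most $(5r+1)\Omega$ equations, and the unknowns outnumber them by at least $\Omega/32$.

By \eqref{eq:heights} and Cauchy's inequality, the coefficients of the system are at most $e^{O(H)}$. Only layers $l=O(\Lambda/q_v)$ of the $f_j$ are involved. By \eqref{eq:frob}, the denominators are cleared by the least common multiple of these $l$, which is at most $e^{O(H)}$. Siegel's lemma gives a nonzero solution of the required size.

By Lemma~\ref{lem:lead}, a nontrivial combination of $\theta_n$ with $\omega(n)>0$ has order $-\max\omega(n)$, the maximum being over the terms that occur. So $Q=0$ would force every $P_j=0$. Hence $Q\ne0$ and $\ord Q\le-D$, which proves the claim.

We also need a tail estimate. Let $G=\sum G_mZ^m$ be a Laurent monomial times a holomorphic function on $\cU$. Suppose that its exponents lie in $\cC_D$ with $D=O(\Lambda)$, and that $|G|_*\le e^{O(H)}$. If $|W'|=O(\Lambda)$ and $\sigma$ is large, then
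\begin{equation}\label{eq:tail}
\sum_{\omega(m)\ge W'}|G_mZ_\sigma^m|\le\exp\bigl(-\gamma_\sigma W'+O(H)+O(\Lambda/q_u)\bigr),
\end{equation}
and the term $O(\Lambda/q_u)$ is absent for $Z_0$. Indeed, $\{m\in\cC_D:\omega(m)\ge W'\}$ is a union of $O(\Lambda)$ quadrants $m^0+\Z_{\ge0}^2$ with $\omega(m^0)\ge W'$ and $|m_i^0|\omega_i=O(\Lambda)$. By Cauchy's inequality and \eqref{eq:tiny}, each quadrant contributes at most $4|G|_*\rho^{-m^0}|Z_\sigma^{m^0}|$. Now use \eqref{eq:prop}, or $|Z_0^m|=e^{-\omega(m)}$.

\textbf{Step 5: a nonzero determinant.}
Let $D\ge\omega_2$, and let $A_1,\dots,A_r\in\cA_D$ be not all zero. Multiply them by
\[
s^{\lfloor D/\omega_1\rfloor}\,t^{\lfloor D/\omega_2\rfloor}(1-s^2)^{\lfloor D/\omega_2\rfloor},
\]
which has nonnegative order. They become polynomials of degree at most $6D/\omega_1$ in $s$ and $2D/\omega_2$ in $t$. Since $\beta_k\omega_1=O(\omega_2)$ by \eqref{eq:config}, Proposition~\ref{prop:zero} gives a constant $C_2>0$ with
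\begin{equation}\label{eq:zero}
\ord\sum_jA_jf_j\le C_2D .
\end{equation}

Put $D_0=256rW$ and $D_i=(C_2+3)rD_{i-1}$. For $1\le i\le r$, let $Q^{(i)},P_j^{(i)},\cE^{(i)}_j$ be given by Step 4 with $D=D_i$. Let $\Delta_i=\det(P_j^{(l)})_{l,j\le i}$ and $\Delta_0=1$. We show by induction that $\ord\Delta_i<0$ for $i\ge1$, so that in particular $\Delta_i\ne0$.

Expand $\Delta_i$ along its last row. The cofactors $A_j$ lie in $\cA_{D'}$ with $D'=rD_{i-1}$, and $A_i=\Delta_{i-1}\ne0$. We have
\[
\Delta_i=Q^{(i)}\sum_{j\le i}A_jf_j-\sum_{j\le i}A_j\cE_j^{(i)} .
\]
By \eqref{eq:pade} and \eqref{eq:zero}, the first term has order at most $-D_i+C_2D'=-3D'$. The second has order greater than $-2D'$. This completes the induction.

Now $\Delta=\Delta_r$ lies in $\cA_{rD_r}$, has integer coefficients, and satisfies $|\Delta|_*\le e^{O(H)}$. Let $Z^m$ be a monomial of least weight in $\Delta$, so that $|\omega(m)|=O(\Lambda)$. All exponents of $t$ in $\Delta$ are $O(\Lambda/q_v)=o(Y)$. By \eqref{eq:sep}, every other monomial therefore has weight at least $\omega(m)+cY$. By \eqref{eq:tail} and \eqref{eq:sizes},
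\begin{equation}\label{eq:nonzero}
|\Delta(Z_0)|\ge e^{-\omega(m)}\bigl(1-e^{-cY+O(H)}\bigr)>0 .
\end{equation}

\textbf{Step 6: taking norms.}
Put $\alpha_i=\sum_j\nu_jP_j^{(i)}(Z_0)$. This is an integer combination of traces of $X$, so it is an algebraic integer in $\K$. For large $\sigma$, \eqref{eq:nu} gives
\[
\sigma(\alpha_i)=\sum_j\nu_jP_j^{(i)}(Z_\sigma)=-\sum_j\nu_j\cE_j^{(i)}(Z_\sigma).
\]
By \eqref{eq:tail} and \eqref{eq:sizes}, $|\sigma(\alpha_i)|\le e^{-\gamma_\sigma W}L^{3d+4+o(1)}$. For small $\sigma$, \eqref{eq:small} gives $|\sigma(\alpha_i)|\le L^{3d+4+o(1)}$. Since $\gamma_\sigma>0$ always, and $\gamma_\sigma=1$ for the identity,
\[
|\mathrm N_{\K/\Q}(\alpha_i)|\le e^{-W}L^{d(3d+4)+o(1)}<1 .
\]
Hence $\alpha_1=\dots=\alpha_r=0$. As $\nu\ne0$, this contradicts \eqref{eq:nonzero}.
\end{proof}

\section{Lattice counting and proof of Theorem~\ref{thm:main}}\label{sec:count}

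\begin{lemma}\label{lem:resonant}
For $Y\ge1$ and each $q\ge1$, at most $6Y^2$ primitive vectors $(q,p)\in\Sigma$ are $Y$-resonant.
\end{lemma}

\begin{proof}
This is clear if $q\le Y$. If $q>Y$, a vector $e$ as in the definition has $e_1\ne0$, and we may take $1\le e_1\le Y$. The inequality $|qe_2-pe_1|\le Y$ forces $0\le e_2\le e_1$. For each such $e$ it has at most $3Y/e_1$ solutions $p$. The total is at most $\sum_{e_1\le Y}3Y(e_1+1)/e_1\le6Y^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:two} we may assume that $X$ is integral. We may also assume that $L$ is large. Eight images of $\Sigma$ under signed permutations of the basis cover the plane. It is thus enough to bound the set $S\subset[0,1)$ of slopes of lattice points of $L\partial B_X$ in $\Sigma$, since each slope accounts for one point of $\Sigma$.

Fix an integer $M\ge2$ with $\log(4k+6)/\log M<\epsilon/2$. At level $j$, divide $[0,1)$ into half-open intervals of length $h^{-2}$, where $h=M^j$. Each has $M^2$ children at level $j+1$. Call an interval \emph{occupied} if it meets $S$, and \emph{crowded} if it has at least $4k+6$ occupied children.

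\textbf{Step 1: crowded intervals lie near resonant vectors.}
Let $\Lambda^{2/3}\le h\le\Lambda$, and let $I$ be crowded. Using every other occupied child, choose $2k+3$ slopes in $S\cap I$ that are at least $(Mh)^{-2}$ apart. The interval $I$ contains at most one fraction of denominator at most $h$. So $k+1$ of the chosen slopes lie strictly between two consecutive such fractions. These fractions are the slopes of a Farey pair $u,v$ with $q_u<q_v$, $q_u\le h$ and $q_v>h/2$.

Write the $k+1$ directions as $\beta_iu+v$ with $\beta_1<\dots<\beta_{k+1}$. Replace $v$ by $v+\lfloor\beta_1\rfloor u$, so that $0\le\beta_1<1$. The inequalities for $q_v$ still hold. The distance from the $i$th slope to the slope of $u$ is
\[
\xi_i=\frac1{q_u(\beta_iq_u+q_v)} .
\]
We have $(Mh)^{-2}\le\xi_i-\xi_{i+1}\le(\beta_{i+1}-\beta_i)/q_v^2$, so $\beta_{i+1}-\beta_i\ge1/(4M^2)$. Also $\xi_k\ge(Mh)^{-2}$, which gives $\xi_1\le\xi_k+h^{-2}\le2M^2\xi_k$. Hence $\beta_kq_u\le4M^2q_v$.

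The first $k$ points thus satisfy \eqref{eq:config} with $4M^2$ in place of $M$. By Proposition~\ref{prop:local}, $u$ is $Y_h$-resonant, where $Y_h=3(\Lambda/h)(\log\Lambda)^2$. Moreover, $I$ comes within $2/(q_uh)$ of the slope of $u$.

\textbf{Step 2: few intervals are crowded.}
A given $u$ accounts for $O(h/q_u)$ intervals. By Lemma~\ref{lem:resonant}, the number of crowded intervals at this level is
\begin{equation}\label{eq:crowded}
O\Bigl(\sum_{q\le h}Y_h^2\,\frac hq\Bigr)=O\Bigl(\frac{\Lambda^2}{h}(\log\Lambda)^5\Bigr)=O\bigl(\Lambda^{4/3}(\log\Lambda)^5\bigr).
\end{equation}

\textbf{Step 3: iteration.}
Let $n_j$ be the number of occupied intervals of level $j$. By \eqref{eq:crowded},
\[
n_{j+1}\le(4k+6)\,n_j+O_M\bigl(\Lambda^{4/3}(\log\Lambda)^5\bigr)\qquad(\Lambda^{2/3}\le M^j\le\Lambda).
\]
At the first level in this range, $n_j\le M^2\Lambda^{4/3}$. After at most $\log\Lambda/\log M$ steps we reach a level with $M^j>\Lambda$. There
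\[
n_j=O_{X,M}\bigl(\Lambda^{4/3+\epsilon/2}(\log\Lambda)^5\bigr).
\]

Consecutive fractions of denominator at most $C_1\Lambda$ are at least $(C_1\Lambda)^{-2}$ apart. So an interval of length less than $\Lambda^{-2}$ meets $O_X(1)$ of the closed intervals between them. By Corollary~\ref{cor:dln}(a), each of those contains at most four elements of $S$. Therefore $\#S=O_{X,\epsilon}(\Lambda^{4/3+\epsilon})$.
\end{proof}

\section{Further directions}\label{sec:further}

The statement one would like is a bound on $m_X(L)$ independent of $L$ for every torus. After Theorem~\ref{thm:two}, this remains open only for integral tori with no second Fuchsian conjugate. For those, including the modular torus, Theorem~\ref{thm:main} is the best we can prove.

The exponent $4/3$ comes from the nonvanishing step \eqref{eq:nonzero}. In a typical cone of height $h$, the coefficients of $\Delta$ have logarithmic size about $\Lambda/h$, while the weights of its monomials are about $h^2/\Lambda$ apart. The leading term dominates once $h^3$ exceeds $\Lambda^2$ by a logarithmic factor, and there are about $h^2$ cones of height $h$. A proof that $\Delta(Z_0)\ne0$ which does not rely on a dominant term would be the natural way to lower the exponent further.

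\end{document}
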